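\documentclass[a4paper,10pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{\Large\textsc{Finiteness of the torus-doubling cascade\\ in quasiperiodically forced quadratic maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that quasiperiodic forcing of any positive amplitude cuts off the
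period-doubling cascade of the quadratic family, as predicted by Kaneko in 1983.
For forcing of amplitude $\eps$, the number of torus doublings that can occur
while the topological entropy is zero is of exact order $\log(1/\eps)$, with
constants independent of the frequency. The upper bound also covers strange
non-chaotic attractors with several bands. It follows from a rigidity theorem
for arbitrary driving systems: if all critical orbits follow the Feigenbaum
itinerary for $N$ steps, then all fibre maps are $O(N^{-\eta})$-close to the
Feigenbaum polynomial.
\end{abstract}

\section{Introduction}

In \cite{K1,K2}, Kaneko investigated the doubling of invariant tori. The
standard model for this phenomenon is the quasiperiodically forced logistic map
\begin{equation}\label{e.kaneko}
 T_{\alpha,\eps}:\T^1\times\R\to\T^1\times\R,\qquad
 T_{\alpha,\eps}(\theta,x)=(\theta+\rho,\ 1-\alpha x^2+\eps\cos2\pi\theta),
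\end{equation}
where $\rho$ is irrational and $\alpha>0$. If $\eps=0$, then increasing $\alpha$
produces attracting tori of periods $1,2,4,\ldots$, and chaos sets in at the
Feigenbaum parameter $a_\infty=1.4011\ldots$, after infinitely many doublings.
Kaneko's computations led him to the conclusion that for $\eps\neq0$ only
finitely many doublings precede the onset of chaos, and that their number grows
logarithmically as $\eps\to0$. Truncated cascades were found at the same time
in \cite{ACS,Fr}.

This truncation is the starting point of a large literature on strange
non-chaotic attractors (SNA). When the cascade stops, the last torus has to
break up in some other way, and the collision and fractalisation routes to SNA
\cite{HH,NK} describe how this happens (see \cite{PNR} for a survey). There is by
now a rigorous theory for some of these attractors. Their existence in forced
quadratic families was proved by Bjerkl\"ov \cite{Bj}. For monotone fibre maps,
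their dimensions were determined by Gr\"oger and J\"ager \cite{GJ} and by
Fuhrmann, Gr\"oger and J\"ager \cite{FGJ}. The truncation itself, however, has to
our knowledge remained unproved. Explanations by renormalisation were proposed
in \cite{KFP,JRT1,JRT3}, on the basis of numerical evidence and conjectures.
Jorba, Rabassa and Tatjer \cite{JRT2} showed, under a non-degeneracy assumption,
that tori of a given period lose their reducibility near the superstable
parameter. This concerns one period at a time, and amplitudes that are small in
terms of that period.

Our aim is to prove the truncation for all amplitudes and frequencies. By a
\emph{cycle of period $p$} we mean $p$ measurable graphs over the base which lie
one above the other and are permuted cyclically (Definition~\ref{d.cycle}).
Periodic tori are cycles, and so are SNA that consist of $p$ such graphs. We
call a map \emph{non-chaotic} if it has zero topological entropy on the set of
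bounded orbits.

\begin{thm}\label{t.kaneko}
Let $\rho$ be irrational and $0<\eps\le1/2$. Denote by $p(\eps)$ the supremum of
the periods of all cycles of all non-chaotic maps $T_{\alpha,\eps}$ with
$\alpha>0$. Then $p(\eps)$ is finite, and
\[
 C^{-1}\log(1/\eps)-C\ \le\ \log_2p(\eps)\ \le\ C\log(1/\eps)
\]
with an absolute constant $C$.
\end{thm}

Neither the shape of the forcing nor the number of frequencies matters. Every
forced map with quadratic fibre maps can be brought into the form
\begin{equation}\label{e.F}
 F(\theta,x)=(\omega(\theta),f_\theta(x)),\qquad f_\theta(x)=a(\theta)-x^2,
\end{equation}
see Section~\ref{s.forced}, and in this form we have

\begin{thm}\label{t.general}
There are absolute constants $C,\eta>0$ with the following property. Let $\omega$
be a minimal rotation of $\T^D$ and let $a:\T^D\to\R$ be continuous. If $F$ is
non-chaotic and has a cycle of period $p\ge16$, then
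\[
 \sup_\theta|a(\theta)-a_\infty|\ \le\ Cp^{-\eta}.
\]
In particular, unless $a$ is constant, the periods of the cycles of the
non-chaotic maps in the family $x\mapsto t+a(\theta)-x^2$, $t\in\R$, are bounded.
\end{thm}

\begin{rem}
Some assumption besides the existence of the cycle is needed, since chaotic
maps can have repelling tori of all periods. Zero topological entropy is a
stronger requirement than a negative Lyapunov exponent on the attractor. We make
no assertion about attracting tori that coexist with an invariant set of
positive entropy.
\end{rem}

The reason behind these results is a rigidity phenomenon in which
quasiperiodicity plays no role. Let $\omega$ be any homeomorphism of a compact
metric space $\Theta$, and let $a:\Theta\to\R$ be continuous. Write
$f^k_\theta=f_{\omega^{k-1}(\theta)}\circ\dots\circ f_\theta$. The \emph{iterated
critical lines} are the functions
\[
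 \xi_k(\theta):=f^k_{\omega^{-k}(\theta)}(0).
\]
Let $\nu(k)$ be the exponent of the largest power of $2$ dividing $k$. For the
Feigenbaum polynomial $Q(x)=a_\infty-x^2$, the sign of $Q^k(0)$ is
$(-1)^{\nu(k)}$. We consider the condition that $F$ imitates this for $n$
doublings:
\begin{equation}\tag{$S_n$}
 (-1)^{\nu(k)}\xi_k(\theta)>0\quad\text{for all }\theta\in\Theta\text{ and }1\le k<2^n.
\end{equation}

\begin{thm}\label{t.rigidity}
There are absolute constants $C,\eta>0$ such that $(S_n)$ with $n\ge2$ implies
\[
 \sup_\theta|a(\theta)-a_\infty|\ \le\ C2^{-\eta n}.
\]
In particular, if $(S_n)$ holds for all $n$, then $a\equiv a_\infty$.
\end{thm}

This includes chaotic driving and bounded noise with arbitrary correlations. It
also cuts off the reverse cascade of band mergings, with no assumption on the
entropy. Indeed, the hypothesis of the next statement implies $(S_n)$.

\begin{cor}
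Let $n\ge2$, and let $B_k$, $k\in\Z/2^n\Z$, be sets with $F(B_k)\subseteq B_{k+1}$
and $\Theta\times\{0\}\subseteq B_0$. Suppose they are arranged like the bands of
the unforced cascade, so that for $0<k<2^n$ the set $B_k$ lies in each fibre
strictly above $B_0$ if $\nu(k)$ is even, and strictly below it otherwise. Then
$\max a-\min a\le2C2^{-\eta n}$.
\end{cor}

In \cite{GJ}, an attractor is analysed through the iterates of a boundary line
of the phase space. Here that part is played by the critical line. We compare
its iterates with the critical orbit of $Q$ by Sullivan's pull-back argument
\cite{Su,MS}, and conclude with the theorem of Dudko and Sutherland \cite{DS} that
the Julia set of $Q$ has dimension less than two. The latter is computer-assisted;
our own arguments are not. The main new ingredient is an a priori bound on the
geometry of the lines $\xi_k$. For periodic compositions of unimodal maps, such
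bounds and the resulting rigidity are due to Smania \cite{Sm1,Sm2}, with
constants that are allowed to depend on the period. The usual proof relies on
this periodicity, and we replace it by a different one. Section~\ref{s.outline}
explains the strategy. The bounds are derived in Section~\ref{s.estimates}, and
the theorems are proved in Section~\ref{s.main}.

\section{Preliminaries}

Throughout, $c$ and $C$ denote positive absolute constants that may change from
line to line, and $A\asymp B$ means $cB\le A\le CB$.

\subsection{Forced quadratic maps}\label{s.forced}

Consider fibre maps $A(\theta)x^2+B(\theta)x+E(\theta)$ with continuous
coefficients, where $A$ has constant non-zero sign. The function
\begin{equation}\label{e.normal}
 u:=-\operatorname{sign}(A)\exp\Big(\sum_{k\ge0}2^{-k-1}\log|A\circ\omega^k|\Big)
\end{equation}
solves $A\cdot(u\circ\omega)=-u^2$. Hence the coordinate $u\cdot(x+B/2A)$ brings
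the system into the form (\ref{e.F}); compare \cite{Se}. For (\ref{e.kaneko}) this
gives
\begin{equation}\label{e.a-kaneko}
 a(\theta)=\alpha(1+\eps\cos2\pi\theta).
\end{equation}

For the rest of this subsection, $\omega$ is a minimal rotation of $\T^D$. All
its iterates are then minimal, and ergodic for Lebesgue measure. The points with
bounded forward orbit form a compact forward invariant set, and $F$ is
\emph{chaotic} if it has positive topological entropy on this set.

\begin{definition}\label{d.cycle}
A \emph{cycle of period $p$} is a family of measurable functions
$\varphi_k:\T^D\to\R$, $k\in\Z/p\Z$, such that
$f_\theta(\varphi_k(\theta))=\varphi_{k+1}(\omega(\theta))$ almost everywhere, and
for $k\neq l$ either $\varphi_k<\varphi_l$ almost everywhere or
$\varphi_k>\varphi_l$ almost everywhere.
\end{definition}

We will detect chaos by a form of the usual horseshoe criterion.

\begin{lem}\label{l.horseshoe}
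Let $q\ge1$, and let $J(\theta)$ be a measurable and uniformly bounded family of
non-degenerate compact intervals with
$f^q_\theta(J(\theta))\supseteq J(\omega^q(\theta))$ almost everywhere. Suppose that,
for a set of $\theta$ of positive measure, $J(\theta)$ contains two intervals with
disjoint interiors whose images under $f^q_\theta$ both contain
$J(\omega^q(\theta))$. Then $F$ is chaotic.
\end{lem}

\begin{proof}
By Poincar\'e recurrence, after replacing $q$ by a multiple, there are three such
intervals for all $\theta$ in a set $V$ of positive measure. Shrinking $V$, we may
assume that $|J(\omega^q(\theta))|$ is bounded below on $V$. Then the middle
interval has length at least some $\delta>0$, so the outer two are $\delta$ apart.
Take $\theta$ whose $\omega^q$-orbit visits $V$ with positive frequency. At each
visit we may prescribe either of the outer intervals, and every sequence of
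choices is realised by an $F^q$-orbit that stays in the intervals $J$. This gives
exponentially many $\delta$-separated segments of bounded orbits.
\end{proof}

\subsection{Schwarzian derivative and cross-ratios}

Let $Su=u'''/u'-\frac32(u''/u')^2$, so that $S(u\circ v)=(Su\circ v)\,v'^2+Sv$
and $S(\sqrt t)=\frac38t^{-2}$. For a monotone quadruple of real numbers, let
\[
 [y_1,y_2,y_3,y_4]:=\frac{|y_2-y_1|}{|y_3-y_2|}\cdot\frac{|y_4-y_3|}{|y_4-y_1|}.
\]
The second factor is at most $1$, and is read as $1$ if $y_4$ is infinite.

\begin{lem}[see {\cite[Chapter IV.1]{MS}}]\label{l.schwarzian}
Suppose $u'\neq0$ and $Su\ge0$ on an open interval $T$. Then $u$ does not
decrease the cross-ratio $[\cdot,\cdot,\cdot,\cdot]$, and $|u'|^{-1/2}$ is concave.
In particular, if $T$ is unbounded to the right, then $|u'|$ is non-increasing.
If $T$ contains the $\delta|I|$-neighbourhood of an interval $I$, then the
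distortion $\max_I|u'|/\min_I|u'|$ is bounded in terms of $\delta$.
\end{lem}

We call $u$ a \emph{root chain on $T$} if it is a composition of non-constant real
affine maps and square roots, all of whose radicands are positive on $T$. A root
chain satisfies $Su\ge0$ and extends univalently to $\C\setminus(\R\setminus T)$.

\subsection{Unforced maps}

For the combinatorics of the doubling cascade we refer to \cite{CE}. We denote
by $a_n$ the parameter in the cascade for which $0$ has period $2^n$ under
$x\mapsto a_n-x^2$. The constant function $a_n$ satisfies $(S_n)$, and $a_\infty$
satisfies $(S_n)$ for all $n$.

\begin{thm}[Block, Misiurewicz; see \cite{ALM}]\label{t.simple}
If a continuous interval map has zero topological entropy, then the period of
each periodic orbit is a power of two. If the period is at least two, the map
interchanges the lower and the upper half of the orbit.
\end{thm}

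Let $J_Q$ be the Julia set of $Q$, and let $P$ be the closure of the critical
orbit. The filled Julia set of $Q$ has no interior, so it equals $J_Q$.

\begin{thm}[\cite{DS,AL}]\label{t.DS}
The Hausdorff dimension of $J_Q$ is less than two. Further, there is $\delta<2$
such that
\[
 \sum_{k\ge0}\ \sum_{Q^k(\zeta)=w}|(Q^k)'(\zeta)|^{-\delta}
\]
is locally bounded on $\{|w|\ge4\}$.
\end{thm}

The first statement is the main result of \cite{DS}. Avila and Lyubich \cite{AL}
show that the critical exponent of the above Poincar\'e series equals the
hyperbolic dimension of $J_Q$, which is at most its Hausdorff dimension. Together
with Koebe's distortion theorem, this gives the second statement.

\section{Outline of the strategy}\label{s.outline}

Each renormalisation is expected to amplify the forcing. This suggests the
logarithmic law, but does not prove it. After about $\log(1/\eps)$ steps the
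effective forcing is of order one, and nothing in the linear theory prevents the
resulting system from being infinitely renormalisable. So a global argument is
needed even for small $\eps$.

Under $(S_n)$, the points $\xi_k(\theta)$ in a fibre bound a nested system of
intervals with the combinatorics of the Feigenbaum Cantor set. Suppose we know
that this system has bounded geometry. Then a quasiconformal map with bounded
dilatation carries the first $N=2^{n-1}$ points of the critical orbit of $Q$ to
the points $\xi_k(\theta)$. It can be lifted $N$ times, through $Q$ on one side and
through the fibre maps on the other. The lifted map is conformal at all points
that escape under $Q$ within $N$ steps, hence outside a set of small area. It is
therefore close to the identity, and this forces $a$ to be close to $a_\infty$.

The difficulty lies in the bounded geometry. For a single map, one starts from
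the shortest interval in a periodic cycle of intervals and pulls back the free
space around it along the cycle. In a forced system, the intervals in one fibre
belong to different orbits, and the orbit we are interested in may never be the
shortest. Instead, we follow the relative gap between the zeros of two
successive renormalisations. If all earlier gaps are at least $\gamma$, where
$\gamma$ is small, then the usual cross-ratio inequality gives only about
$\gamma/4$ for the next one. However, this inequality is sharp only for M\"obius
maps, whereas our inverse branches have square-root singularities at known
places. Taking these into account, and using that the room available for the
pull-back grows at the half-way time, we improve the factor $1/4$ to
\[
 \tfrac38(1+\sqrt3)=1.02\ldots>1 .
\]
This closes the induction.

Finally, $(S_n)$ has to be derived from the dynamics. A cycle of high period
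prevents the critical values from being too low. If they are too high over some
part of the base, then each visit to this part doubles the number of orbits, and
the entropy is positive.

\section{Estimates on the iterated critical lines}\label{s.estimates}

In this section, $\omega$ is a homeomorphism of a compact metric space and $a$ is
continuous. For $m\ge0$ we put
\[
 g_{m,\theta}:=(-1)^mf_\theta^{2^m},\qquad s_m:=(-1)^m\xi_{2^m}.
\]
When the level $m$ is fixed, we write $\theta^+=\omega^{2^m}(\theta)$, and a
superscript $+$ on a quantity depending on $\theta$ means evaluation at
$\theta^+$. The argument $\theta$ is often omitted. As the maps $g_m$ are even, we
have
\begin{equation}\label{e.recursion}
 g_{m+1}=-g_m^+\circ g_m,\qquad g_m(0)=s_m^+,\qquad g_m(s_m)=-s_{m+1}^+ .
\end{equation}
For $m<0$ we let $s_m=z_m=\infty$. For the rest of the section we assume
$(S_n)$, so that $s_m>0$ for $m<n$. We first describe the central branches of the
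$g_m$ and their inverses; working with the latter goes back to Epstein \cite{Ep}.

\begin{lem}\label{l.branches}
There are functions $z_0>\dots>z_{n-1}>0$ such that the following hold for
$0\le m<n$.
\begin{itemize}
\item[(a)] $g_m$ is a decreasing diffeomorphism from $(0,z_{m-1})$ onto
 $(-s_{m-1}^+,s_m^+)$, and $g_m(z_m)=0$.
\item[(b)] $s_m<z_{m-1}$. If $m\le n-2$, then $z_m<s_m$ and $g_m(z_{m+1})=z_m^+$.
\item[(c)] There is a decreasing root chain $U_m=U_{m,\theta}$ on
 $T_m:=(-s_{m-1}^+,s_{m-2}^+)$ with $U_m(g_m(x))=x^2$ for $0\le x<z_{m-1}$. If
 $m\le n-2$, then
 \begin{equation}\label{e.U}
  U_{m+1}(t)=U_m\Big(\sqrt{U_m^+(-t)}\Big).
 \end{equation}
\end{itemize}
\end{lem}

\begin{proof}
For $m=0$, (a) and (c) hold with $z_0=\sqrt a$ and $U_0(t)=a-t$. Suppose they hold
up to level $m$. For $i<m$, the number $g_i(s_m)$ is a value of
$(-1)^i\xi_{2^m+2^i}$ and hence positive. So $s_m<z_{i-1}$ implies $s_m<z_i$, and
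we obtain $s_m<z_{m-1}$.

Now let $m\le n-2$. Then $g_m(s_m)<0$, so $z_m<s_m$. The map $g_m$ sends
$(0,z_m)$ onto $(0,s_m^+)\subseteq(0,z_{m-1}^+)$. By (\ref{e.recursion}), this
yields (a) at level $m+1$ and $g_m(z_{m+1})=z_m^+$. For $t\in T_{m+1}$, the number
$\sqrt{U_m^+(-t)}$ lies in $(0,z_{m-1}^+)\subseteq T_m$. Hence (\ref{e.U}) defines
a root chain on $T_{m+1}$, and it has the required property.
\end{proof}

For $1\le k\le2^m$, let $I_{m,k}(\theta)$ be the closed interval with endpoints
$\xi_k(\theta)$ and $\xi_{k+2^m}(\theta)$. We call $I_{m,2^m}$ the \emph{central
interval} of level $m$, and $I_{m+1,k}$ and $I_{m+1,k+2^m}$ the \emph{children} of
$I_{m,k}$.

\begin{prop}\label{p.bounds}
There are absolute constants $\gamma,c>0$ such that $(S_n)$ implies the following,
for all $\theta$ and $1\le k\le2^m$.
\begin{itemize}
\item[(i)] $z_{m-1}\ge(1+\gamma)z_m$ for $0\le m<n$.
\item[(ii)] If $m\le n-3$, then $f_\theta^{2^m-k}$ maps $I_{m,k}(\theta)$
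 diffeomorphically onto a central interval $I$ of level $m$. Its inverse extends
 to a root chain on the $c|I|$-neighbourhood of $I$.
\item[(iii)] If $m\le n-3$, then the children of $I_{m,k}$ are disjoint
 subintervals of $I_{m,k}$. Both of them, and the gap between them, have length
 at least $c|I_{m,k}|$.
\item[(iv)] If $m\le n-4$, then this gap contains a point at distance at least
 $c|I_{m,k}|$ from both children which is mapped to $0$ in at most $3\cdot2^m$
 steps.
\end{itemize}
\end{prop}

The proof requires a sharpened cross-ratio inequality. For $0<B<B_2$ and $t<B$,
let
\[
 \Psi(t):=\sqrt{\frac{B_2-t}{B-t}}\,.
\]
For $t_1<t_2<t_3<B$ we put
\begin{equation}\label{e.R}
 R(t_1,t_2,t_3;B,B_2):=\frac{\Psi(t_2)-\Psi(t_1)}{\Psi(t_3)-\Psi(t_2)}
 =\frac{t_2-t_1}{t_3-t_2}\cdot\frac{B-t_3}{B-t_1}\cdot
 \frac{\Psi(t_2)+\Psi(t_3)}{\Psi(t_1)+\Psi(t_2)}\,.
\end{equation}
The last factor is at least $1$. The derivative $\Psi'$ is proportional to
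$w(t)=(1-t/B)^{-3/2}(1-t/B_2)^{-1/2}$, so that
$R=\int_{t_1}^{t_2}w\big/\int_{t_2}^{t_3}w$. If $B_2=\infty$ or $B=B_2=\infty$, we
let $\Psi$ be a primitive of $w$ and define $R$ by this quotient. Since $w'/w$
decreases when $B$ or $B_2$ increases, $R$ is increasing in $B$ and in $B_2$. It
is decreasing in $t_1$, and unchanged when all five arguments are multiplied by
the same positive number.

\begin{lem}\label{l.cross}
Let $0\le m<n$, $B=s_{m-2}^+$ and $B_2=s_{m-4}^+$. Let $Y:T_m\to\R$ be either
$U_{m,\theta}$ or, if $m\ge1$, the function $t\mapsto U_{m-1,\tilde\theta}(-t)$ with
$\tilde\theta=\omega^{2^{m-1}}(\theta)$. Then for $t_1<t_2<t_3$ in $T_m$,
\[
 [Y(t_1),Y(t_2),Y(t_3),Y(B)]\ \ge\ R(t_1,t_2,t_3;B,B_2),
\]
where $Y(B)$ denotes the limit from the left.
\end{lem}

\begin{proof}
It suffices to show $SY\ge S\Psi$. Then Lemma~\ref{l.schwarzian} applies to
$Y\circ\Psi^{-1}$, and the claim follows because $\Psi(t)\to\infty$ as $t\to B$.
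For $m\le1$, the function $\Psi$ is affine and there is nothing to show.

Let $m\ge2$. By (\ref{e.U}), in both cases $Y=W\circ\sqrt V$, where $W$ is a root
chain and $V$ is the function $U_{m-2}$ at the base point
$\omega^{-2^{m-2}}(\theta^+)$. Hence $SY\ge\frac38(V'/V)^2$. The function $V$
vanishes at $B$, and it is a root chain on $(-s_{m-3}^+,B_2)$. In the M\"obius
coordinate $v=1/(B_2-t)$ this interval is unbounded to the right, so $|dV/dv|$ is
non-increasing. Thus $V(t)\le|dV/dv|(t)\cdot(v(B)-v(t))$ for $t\in T_m$, that is,
\[
 \frac{|V'(t)|}{V(t)}\ \ge\ \frac1{B-t}-\frac1{B_2-t}\,.
\]
If $B_2=\infty$, the same follows with $v=t$. On the other hand, $\Psi$ is the
square root of a M\"obius map (up to an affine map if $B_2=\infty$), and
$S\Psi=\frac38\big(\frac1{B-t}-\frac1{B_2-t}\big)^2$.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{p.bounds}]
(i) Write $b=1+\gamma$ and $\kappa=(1+\sqrt3)/2$. Below, $o(1)$ refers to
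$\gamma\to0$ and is uniform in all other data. The case $m=0$ is trivial. Let
$m\ge1$ and assume the claim at all lower levels, for all base points. Fix
$\theta_0$, and let $\theta_1=\omega^{2^{m-1}}(\theta_0)$ and
$\theta_2=\omega^{2^m}(\theta_0)$. Put
\[
 z:=\frac{z_{m-1}(\theta_1)}{s_{m-1}(\theta_1)}\in(0,1),\qquad
 Z:=\frac{z_{m-2}(\theta_1)}{s_{m-1}(\theta_1)}\in(1,\infty].
\]

\emph{From $\theta_2$ to $\theta_1$.} At $\theta_2$, the induction hypothesis and
Lemma~\ref{l.branches}(b) give
\[
 s_{m-1}>s_m,\qquad s_{m-2}\ge z_{m-2}\ge bz_{m-1}\ge bs_m,\qquad
 s_{m-4}\ge z_{m-4}\ge b^3s_m .
\]
The function $Y(t)=U_{m-1,\theta_1}(-t)$ sends the points $-s_{m-1},0,s_m,s_{m-2}$
at $\theta_2$ to the points $0,z_{m-1}^2,s_{m-1}^2,z_{m-2}^2$ at $\theta_1$, the
outer two as limits. Therefore Lemma~\ref{l.cross} yields
\[
 \frac{z^2}{1-z^2}\,(1-Z^{-2})\ \ge\ X:=R(-1,0,1;b,b^3).
\]
For $B=b$ and $B_2=b^3$ we have $\Psi(1)\to\sqrt3$ and $\Psi(0),\Psi(-1)\to1$ as
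$\gamma\to0$. So $X=(\kappa/2+o(1))\gamma$ by (\ref{e.R}). It follows that
\begin{equation}\label{e.first}
 Z-1\ \ge\ 1-Z^{-1}\ \ge\ \tfrac12(1-Z^{-2})\ \ge\ y\gamma,\qquad\text{where }
 y:=\frac X\gamma\cdot\frac{1-z^2}{2z^2}\,.
\end{equation}
With $r:=z/(1-z)$, we have $(1+z)/z=2+1/r$ and hence
\begin{equation}\label{e.ry}
 ry=(\kappa+o(1))\Big(\frac12+\frac1{4r}\Big).
\end{equation}

\emph{From $\theta_1$ to $\theta_0$.} At $\theta_1$, we have
$s_{m-3}\ge z_{m-3}\ge bZs_{m-1}$ and $s_{m-5}\ge z_{m-5}\ge b^3Zs_{m-1}$. The
function $U_{m-1,\theta_0}$ sends the points $0,z_{m-1},s_{m-1}$ at $\theta_1$ to
the points $z_{m-1}^2,z_m^2,0$ at $\theta_0$. Lemma~\ref{l.cross} at level $m-1$
gives
\[
 \frac{z_{m-1}(\theta_0)^2}{z_m(\theta_0)^2}-1\ \ge\ R_0:=R(0,z,1;bZ,b^3Z).
\]
It remains to show that $R_0\ge b^2-1=(2+\gamma)\gamma$.

Dropping the last factor in (\ref{e.R}) and using (\ref{e.first}), we find
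\[
 R_0\ \ge\ r\Big(1-\frac1{bZ}\Big)\ \ge\ \frac\gamma b\,(r+ry).
\]
By (\ref{e.ry}), this is at least $3\gamma$ if $\gamma$ is small and
$r\notin[\frac1{10},4]$. If $r\in[\frac1{10},4]$, then $y$ is bounded and
$z\le4/5$. By monotonicity we may replace $Z$ by $1+y\gamma$. Then
$B-1=(y+1+o(1))\gamma$ and $B_2-1=(y+3+o(1))\gamma$, while $\Psi(0)$ and $\Psi(z)$
are $1+o(1)$. Since $\sqrt{(y+1)(y+3)}\ge y+\sqrt3$, we obtain from (\ref{e.R})
and (\ref{e.ry})
\begin{align*}
 \frac{R_0}\gamma\ &\ge\ r\cdot\frac{y+1+\sqrt{(y+1)(y+3)}}2+o(1)
 \ \ge\ r(y+\kappa)+o(1)\\
 &=\ \kappa\Big(\frac12+\frac1{4r}+r\Big)+o(1)\ \ge\ \frac{3\kappa}2+o(1).
\end{align*}
As $3\kappa/2>2.04$, the induction step works for a sufficiently small absolute
constant $\gamma$, which we now fix.

\medskip
(ii) By (i) and Lemma~\ref{l.branches}(b), we have $s_{m-2}\ge bs_m$,
$s_{m-1}\ge bs_{m+1}$ and $s_{m-1}>s_m>s_{m+1}$. Thus $T_m$ contains a
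neighbourhood of $[-s_{m+1}^+,s_m^+]=g_m([0,s_m])$ of definite relative size. By
(\ref{e.U}), the root chain $a-U_m$ is the composition of $t\mapsto(-1)^mt$ with
$2^m-1$ inverse branches of fibre maps. The intervals $I_{m,k}$ are the successive
images of $[0,s_m]$, so the inverses in (ii) are the initial parts of this
composition.

\medskip
(iii) Let $x_i:=(-1)^m\xi_{i2^m}/s_m$ and $G(x):=g_m(s_mx)/s_m^+$. Then $x_1=1$,
$x_2=-s_{m+1}/s_m\in(-1,0)$ and $G(x_i)=x_{i+1}^+$. The even map $G$ sends $[0,1]$
decreasingly onto $[x_2^+,1]$, so all $x_i$ lie in $[-1,1]$. As $U_m$ has bounded
distortion on $g_m([0,s_m])$,
\begin{equation}\label{e.G}
 |G(x)-G(\tilde x)|\asymp|x^2-\tilde x^2|\qquad\text{for }x,\tilde x\in[-1,1].
\end{equation}
By $(S_n)$, the numbers $x_3,x_4,x_5$ are positive and $x_6$ is negative.

From (\ref{e.G}) we get $1-x_3\asymp x_4^+-x_2^+\ge|x_2^+|$ and
$x_2^2\asymp1-x_3^+$. So the minimum $\mu$ of $|x_2|$ over the base, which is
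positive by compactness, satisfies $\mu^2\ge c\mu$. Hence
\[
 x_4-x_2\ge|x_2|\ge c\qquad\text{and}\qquad 1-x_3\ge c .
\]
Next, $x_5^2\asymp1-x_6^+\ge1$, so $x_5\ge c$. Then
$G(x_4)-G(x_5)=x_5^+-x_6^+\ge c$, so $x_5-x_4\ge c$. Finally
$G(x_4)-G(x_3)=x_5^+-x_4^+\ge c$, so $x_3-x_4\ge c$.

In these coordinates the central interval is $[x_2,x_1]$, and its children are
$[x_2,x_4]$ and $[x_3,x_1]$. This proves (iii) for $k=2^m$. For the other $k$, the
points $\xi_{k+i2^m}$ with $0\le i\le3$ are $k$-th images of points of
$[-s_m,s_m]$, so they lie in $I_{m,k}$. The diffeomorphism in (ii) has bounded
distortion and takes them to the points $\xi_{(i+1)2^m}$. The claim follows.

\medskip
(iv) By (ii) it suffices to find such a point in the central interval which is
mapped to $0$ in $2^{m+1}$ steps. We have $|x_2|<x_3$, because
$G(x_2)=x_3^+>x_4^+=G(x_3)$. So, up to the sign $(-1)^m$, the gap contains
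$(s_{m+2},s_{m+1})$, and we take the point $z_{m+1}$. At level $m+1$, the map $G$
sends $s_{m+2}/s_{m+1}$, $z_{m+1}/s_{m+1}$ and $1$ to $x_3^+\ge c$, $0$ and
$x_2^+\le-c$. By (\ref{e.G}), $z_{m+1}$ has distance at least
$cs_{m+1}\asymp s_m$ from both $s_{m+2}$ and $s_{m+1}$.
\end{proof}

\section{Rigidity and the length of the doubling cascade}\label{s.main}

We begin with an estimate for the Feigenbaum polynomial alone. Let
\[
 K_N:=\{\zeta\in\C\mid|Q^N(\zeta)|\le4\}.
\]
These sets decrease to $J_Q$, so $\area(K_N)\to0$ by Theorem~\ref{t.DS}. This
would suffice for the finiteness of the cascade. For the logarithmic law we need
a rate, which we obtain from the expansion of the hyperbolic metric, in the
manner of McMullen \cite{Mc}.

\begin{lem}\label{l.area}
There is $\eta>0$ such that $\area(K_N)\le CN^{-\eta}$ for all $N\ge1$.
\end{lem}

\begin{proof}
Let $A=\{4<|w|\le18\}$. We show that for some $\beta>0$
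\begin{equation}\label{e.growth}
 |(Q^k)'(\zeta)|\ge ck^\beta\qquad\text{whenever }Q^k(\zeta)\in A .
\end{equation}
Since $K_N\setminus J_Q\subseteq\bigcup_{k>N}Q^{-k}(A)$, Theorem~\ref{t.DS} then
gives
\[
 \area(K_N)\le\int_A\ \sum_{k>N}\ \sum_{Q^k(\zeta)=w}|(Q^k)'(\zeta)|^{-2}\,d\area(w)
 \le CN^{-\beta(2-\delta)}.
\]

We apply Proposition~\ref{p.bounds} to $a\equiv a_\infty$. The intervals of each
level cover $P$. Equip $\Omega=\C\setminus P$ with its hyperbolic metric, whose
density is at most $2/\dist(\cdot,P)$. Let $Q^k(\zeta)\in A$ with $k\ge8$, and
put $l=\lfloor k/2\rfloor$. We claim that $\zeta$ is at bounded hyperbolic
distance from $Q^{-l}(P)\setminus P$.

Choose $m$ with $2^{m+3}\le k<M:=2^{m+4}$. Let $x\in P$ be closest to $\zeta$, let
$d=|\zeta-x|\le20$, and let $I_{m+4,j}$ contain $x$. Suppose that
$d\le\sigma|I_{m+4,j}|$ with $\sigma$ small. By part (ii) and Koebe's theorem,
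$Q^{M-j}(\zeta)$ is within $C\sigma|I_{m+4,M}|$ of $I_{m+4,M}$. As
$|I_{m+4,1}|\asymp|I_{m+4,M}|^2$, the next iterate is within
$C\sigma|I_{m+4,1}|$ of $I_{m+4,1}$. Using (ii) once more, we get
$|Q^{2M-j}(\zeta)|\le4$. This is impossible, because $2M-j>k$. Hence
$d\ge c|I_{m+4,j}|$.

By part (iii), $x$ therefore lies in an interval of level at most $m$ whose length
is comparable to $d$. By part (iv), this interval contains a point $w$ with
$\dist(w,P)\ge cd$ that reaches $0\in P$ in at most $3\cdot2^m\le l$ steps. Join
$\zeta$ to $w$ by moving a distance $d$ vertically away from $\R$, then
horizontally, and then vertically. This path has length at most $Cd$ and stays at
distance at least $cd$ from $P\subseteq\R$. This proves the claim.

Now $Q^l:\C\setminus Q^{-l}(P)\to\Omega$ is a covering map. So the norm of
$DQ^l(\zeta)$ in the metric of $\Omega$ is the ratio of the hyperbolic densities of
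$\C\setminus Q^{-l}(P)$ and $\Omega$ at $\zeta$. This ratio is always at least $1$.
By the claim, and by comparison with a punctured disc in the universal cover of
$\Omega$, it is at least some absolute $\lambda>1$. Repeating the argument for
$Q^l(\zeta)$, and so on, we see that the norm of $DQ^k(\zeta)$ is at least
$c\lambda^{\log_2k}$. The density of $\Omega$ is bounded below on
$\{|\zeta|\le18\}$ and bounded above on $A$, so (\ref{e.growth}) follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{t.rigidity}]
The inequalities $0<s_1<s_0$ read $a\circ\omega<a^2<2a\circ\omega$. Evaluating them
at the extrema of $a>0$ gives $1<a<2$. So we may assume $n\ge4$. Fix $\theta$, let
$N=2^{n-1}$ and put $\theta_i=\omega^{N-i}(\theta)$.

We first construct a $K$-quasiconformal homeomorphism $h_0$ of $\C$, with $K$
absolute, which commutes with complex conjugation, is the identity on
$\{|\zeta|\ge4\}$, and satisfies the case $i=0$ of
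\begin{equation}\label{e.match}
 h_i(Q^k(0))=\xi_k(\theta_i)\qquad\text{for }1\le k\le N-i .
\end{equation}
Consider the intervals $I_{m,k}(\theta_0)$ with $m\le n-2$, and the corresponding
intervals for $Q$. Which endpoint of $I_{m,k}$ is the larger one is determined by
the signs of $\xi_1,\dots,\xi_{k-1}$, so the two systems are ordered in the same
way. To each interval $I$ attach the concentric disc of diameter $(1+\sigma)|I|$.
If $\sigma$ is a small absolute constant, then by Proposition~\ref{p.bounds}(iii)
the closed discs of the two children are disjoint and lie in the interior of the
disc of $I$. Up to real affine maps, these configurations of three circles range
over a compact family. On each circle, and on each disc of level $n-2$, let $h_0$
be the affine map which takes the interval for $Q$ increasingly onto the interval
for $F$. By compactness, $h_0$ extends to the regions between the circles,
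symmetrically and with bounded dilatation. The same holds between the outermost
circle and $\{|\zeta|=4\}$, since $[0,1]\subseteq I_{0,1}\subseteq[-2,2]$. The
endpoints of the intervals of level $n-2$ are $\xi_1,\dots,\xi_N$, so
(\ref{e.match}) holds.

Suppose that $i<N$, and that $h_i$ is $K$-quasiconformal, increasing on $\R$,
conformal outside $K_i$, of the form $\zeta+O(1/\zeta)$ at infinity, and satisfies
(\ref{e.match}). Then $h_i$ maps the critical value of $Q$ to
$\xi_1(\theta_i)=a(\theta_{i+1})$, the critical value of $f_{\theta_{i+1}}$. Hence
it lifts to a homeomorphism $h_{i+1}$ with
\[
 a(\theta_{i+1})-h_{i+1}(\zeta)^2=h_i(a_\infty-\zeta^2),
\]
and with the right choice of sign
\begin{equation}\label{e.expansion}
 h_{i+1}(\zeta)=\zeta+\frac{a(\theta_{i+1})-a_\infty}{2\zeta}+O(\zeta^{-3}).
\end{equation}
The map $h_{i+1}$ is $K$-quasiconformal, odd, increasing on $\R$ and conformal
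outside $K_{i+1}$. It satisfies (\ref{e.match}) up to signs, and the signs are
correct by $(S_n)$.

Let $h=h_N$. By (\ref{e.expansion}) and Green's formula,
\[
 a(\theta)-a_\infty=\frac2\pi\int_{K_N}\bar\partial h\ d\area .
\]
We have $|\bar\partial h|\le\frac{K-1}{K+1}|\partial h|\,\mathbf 1_{K_N}$, and
$\|\partial h-1\|_{L^2(\C)}=\|\bar\partial h\|_{L^2(\C)}$ since the Beurling
transform is an isometry. Together these give
$\|\bar\partial h\|_{L^2}\le C\area(K_N)^{1/2}$. By the Cauchy--Schwarz inequality
and Lemma~\ref{l.area},
\[
 |a(\theta)-a_\infty|\le C\area(K_N)\le C2^{-\eta n}.\qedhere
\]
\end{proof}

From now on, $\omega$ is a minimal rotation of $\T^D$. Theorem~\ref{t.general}
follows from Theorem~\ref{t.rigidity} and the next statement. Its first step is a
measurable version of an argument known for periodic strips, see \cite{FJJK,AMM}.

\begin{prop}\label{p.entropy}
Suppose $F$ is non-chaotic and has a cycle of period $p\ge16$. Then $p=2^n$ for
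some $n$, and $(S_{n-2})$ holds.
\end{prop}

\begin{proof}
We use the notation $g_m,s_m$ and the identities (\ref{e.recursion}), which require
no sign condition. In Steps 1 to 3, all statements are meant for almost every
$\theta$.

\emph{Step 1: the order of the cycle.} Let $L$ be the piecewise linear map of
$[1,p]$ that permutes the integers as $F$ permutes the graphs. The $p-1$ intervals
between neighbouring graphs cover each other at least as prescribed by the
transition matrix of $L$. They are uniformly bounded, since by recurrence the
graphs consist of bounded orbits. If $L$ had positive entropy, some power of the
matrix would have a diagonal entry of at least $2$, contradicting
Lemma~\ref{l.horseshoe}. So Theorem~\ref{t.simple} applies to $L$ and its
iterates, and $p=2^n$.

Number the graphs so that $\varphi_1$ is the top one. Then
$|\varphi_0|<|\varphi_k|$ for $k\neq0$, so $\varphi_k$ has the sign of
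$\varphi_k-\varphi_0$. Thus $F$ preserves the order of the graphs up to $\varphi_0$
and reverses it from $\varphi_0$ on. By Theorem~\ref{t.simple}, the graphs of odd
index form the upper half, so $F$ reverses their order. Consequently, $F^2$ acts
on the graphs of even index by a permutation of the same type, with the same
turning point $\varphi_0$, but upside down. By induction,
\begin{equation}\label{e.signs}
 (-1)^{\nu(k)}\varphi_k>0\qquad\text{for }0<k<2^n .
\end{equation}

\emph{Step 2: the critical line does not overshoot.} Fix $m$ and put
$y_k=(-1)^m\xi_{k2^m}$. Suppose that $s_m,s_{m+1}>0$ and that $g_m$ decreases on an
interval $J=[0,z_m]$ with $g_m(z_m)=0$. We claim that $y_3\ge0$, and that $y_k\ge0$
for all odd $k$ if in addition $s_{m+2}>0$.

Write $g^k$ for the composition of $k$ successive maps $g_m$. As $g_m(s_m)<0$, we
have $z_m<s_m$. So $J$ splits into an interval $J_0\ni0$ that is mapped onto
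$[z_m^+,s_m^+]$ and an interval $J_1$ that is mapped onto $J^+$. In the appropriate
fibres, $g^k(J_1)\supseteq J$ for all $k\ge1$, and $g^2(J_0)\supseteq[y_2,0]$. If
$y_4=s_{m+2}>0$, then $g^2([y_2,0])\supseteq[y_2,y_4]\supseteq[y_2,0]$. So for each
$k\ge3$ in the claim, $g^{k-1}(J_0)$ contains $0$, and $g^k(J_0)$ contains both
$s_m$ and $y_k=g^k(0)$. If $y_k<0$, it contains $J$. By Lemma~\ref{l.horseshoe},
applied to $(-1)^mJ$ with $q=k2^m$, this happens only on a null set.

\emph{Step 3: induction on the level.} We show for $m<n$ that $s_m>0$, and that
$g_m$ decreases on $[0,z_{m-1}]$ and has a zero $z_m$ with
$|\varphi_0|<z_m<z_{m-1}$. For $m=0$, this follows from
$g_0(\varphi_0)=\varphi_1\circ\omega>0$.

Assume it up to level $m\le n-2$. For $i<m$, the number $g_i(s_m)$ is a value of
the function $y_k$ of level $i$ with $k=2^{m-i}+1$. It is non-negative by Step~2,
since $k=3$ if $i=m-1$, and $s_{i+2}>0$ otherwise. Successively we get
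$s_m\le z_i$ for $i=0,\dots,m-1$. Hence $g_{m+1}=-g_m^+\circ g_m$ decreases on
$[0,z_m]$. It is negative at $z_m$, and positive at $|\varphi_0|$ by
(\ref{e.signs}). This gives the assertion at level $m+1$.

\emph{Step 4: all base points.} By Steps 2 and 3 and continuity, we have
everywhere $s_m\ge0$ for $m<n$, and $(-1)^m\xi_{k2^m}\ge0$ for $m\le n-3$ and odd
$k$. Let $m\le n-2$. If $s_m(\theta)=0$, then (\ref{e.recursion}) gives
$s_m^+=-s_{m+1}^+$, so $s_m^+=0$. Thus the zero set of $s_m$ is a closed null set
which the minimal rotation $\omega^{2^m}$ maps into itself, and so it is empty.
Finally, let $m\le n-3$ and let $k$ be odd. If $\xi_{k2^m}$ vanished at some point,
then $2^{m+1}$ steps later we would have $(-1)^m\xi_{(k+2)2^m}=-s_{m+1}<0$, which
has been excluded. This proves $(S_{n-2})$.
\end{proof}

It remains to see that exponentially small forcing leaves $n$ doublings intact.

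\begin{prop}\label{p.lower}
There is an absolute constant $C$ such that, if $n\ge3$ and
$\sup|a-a_n|\le C^{-n}$, then $F$ is non-chaotic and has an attracting cycle of
period $2^n$ consisting of continuous graphs.
\end{prop}

\begin{proof}
Let $p=2^n$, $q(x)=a_n-x^2$ and $c_k=q^k(0)$. Apply Proposition~\ref{p.bounds} to
$q$ with $m=n-3$. The intervals of level $m$ have lengths between $c^n$ and $4$,
and the iterates of $q$ from one of them to a later one, up to the central
interval, have bounded distortion. The critical orbit passes through the central
interval eight times per period, and $|q'|\le4$ there. Hence there is
$1\le L\le C^n$ with $|(q^l)'(c_k)|\le L$ whenever $k\ge1$ and $k+l\le p$.

Let $r=1/(100pL)$ and suppose $\sup|a-a_n|\le r^2$. For $|x|\le r$, the errors
$e_k=f_\theta^k(x)-c_k$ satisfy
\[
 e_k=\sum_{i=0}^{k-1}(q^{k-i-1})'(c_{i+1})\cdot
 \big(a(\omega^i(\theta))-a_n-e_i^2\big)\qquad(1\le k\le p).
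\]
By induction, $|e_k|\le r/50$ and $|\partial_xe_k|\le1/50$ for these $k$. Moreover,
$|c_k|>r/2$ for $0<k<p$. Otherwise $q^k$ would contract $[-r,r]$ into itself, and
the periodic point $0$ would be its fixed point. It follows that $F$ satisfies
$(S_n)$, and that $F^p$ contracts $\T^D\times[-r,r]$ onto a continuous graph whose
first $p-1$ images are disjoint from it. This is the required cycle.

Consider a bounded orbit. Unless it is eventually negative, it enters
$[-s_0,s_0]$. Suppose it enters $[-s_m,s_m]$ with $m<n$. By
Lemma~\ref{l.branches}, its subsequent images under the maps $g_m$ lie in
$[-s_{m+1},s_m]$; for $m=n-1$ we use here that $|s_n|\le r/50<s_{n-1}$. If they are
all positive, then the signs of the orbit are eventually $2^m$-periodic. If not,
the orbit enters $[-s_{m+1},s_{m+1}]$ or, for $m=n-1$, the interval $[-r,r]$. So
every ergodic measure is carried either by the cycle or by the orbits with a given
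periodic sequence of signs. On such a set all iterates of the fibre maps are
monotone. Its entropy is therefore zero by Bowen's inequality
\cite[Theorem 17]{Bo}, and the variational principle completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{t.kaneko}]
Suppose $T_{\alpha,\eps}$ is non-chaotic and has a cycle of period $p\ge16$. By
(\ref{e.a-kaneko}) and Theorem~\ref{t.general}, we have
$|\alpha-a_\infty|+\alpha\eps\le Cp^{-\eta}$. If $p$ exceeds an absolute constant,
this implies $\alpha\ge1$ and then $\eps\le Cp^{-\eta}$, which is the upper bound.
The lower bound follows from Proposition~\ref{p.lower} with $\alpha=a_n$, which
applies as soon as $2\eps\le C^{-n}$.
\end{proof}

\begin{rem}
The same bounds hold for the model of Heagy and Hammel \cite{HH}, whose fibre maps
are $r(\theta)x(1-x)$ with $r(\theta)=r_0(1+\eps\cos2\pi\theta)$ and $r_0>0$. Here
the function $u>0$ from (\ref{e.normal}) satisfies $4a=u^2-2u\circ\omega$ and
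$r=u^2/(u\circ\omega)$. Let $r_\infty=3.569\ldots$ be the positive solution of
$4a_\infty=r_\infty^2-2r_\infty$. Subtracting this equation from the first one gives
$(r_\infty-2)\sup|u-r_\infty|\le4\sup|a-a_\infty|$. So Theorem~\ref{t.general}
yields $\sup|r-r_\infty|\le Cp^{-\eta}$ for large $p$. Conversely,
$\sup|u-r_0|\le r_0\eps$ by (\ref{e.normal}), so Proposition~\ref{p.lower} applies
as before.
\end{rem}

\end{document}
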